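\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}

\title{Samelson products and exotic families of symplectomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

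\begin{document}

\begin{abstract}
Gromov showed that the symplectomorphism group of $\CP^2$ retracts onto the projective unitary group. We prove that the analogous statement for $\CP^m$ is false for $m=6$ and for every sufficiently large $m$. For large $m$ we find a sphere of symplectomorphisms of $\CP^m$ which contracts through diffeomorphisms but not through symplectomorphisms. The same holds for quadrics, for tori, and for all complete intersections of small codimension.

The first part of the paper builds smoothly trivial families whose derivative is a Samelson product in the unitary group. The second part shows that this derivative still obstructs a contraction on the closed manifold. The two parts can be run at the same prime only when that prime is slightly larger than the complex dimension and divides the order of a suitable group of homotopy spheres. Chebotarev's theorem supplies such a prime in every large dimension.
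\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Fix a closed connected symplectic manifold $(M,\omega)$ of real dimension $2m$. The groups $\Symp(M)\subset\Diff(M)$ carry the $C^\infty$-topology and are based at the identity.

\begin{definition}
A based map $Y\to\Symp(M)$ from a finite complex is an \textbf{exotic family} if it is nullhomotopic in $\Diff(M)$ but not in $\Symp(M)$. We write
\begin{equation}
\KK_k(M)=\ker\big(\pi_k\Symp(M)\to\pi_k\Diff(M)\big).
\end{equation}
\end{definition}

Determining these kernels is the \emph{symplectic isotopy problem}. For surfaces they vanish, by Moser's argument. In dimension four, Gromov \cite{Gr85} proved that $PU(3)\to\Symp(\CP^2)$ is a homotopy equivalence, and Abreu and McDuff \cite{AM} went on to treat rational ruled surfaces. Seidel \cite{Se08} showed that $\KK_0\ne0$ for every complete intersection surface other than the plane and the quadric.

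In higher dimensions, symplectic phenomena invisible to $\Diff(M)$ have been found on products of projective spaces \cite{Se99} and on projective hypersurfaces \cite{Tk}. Rubin-Blaier \cite{RB} used quantum Massey products to exhibit an element of infinite order in $\KK_0$ of a Fano threefold. Smith and Ward \cite{SW} recently used refined Gromov--Witten classes to distinguish isotopy classes of forms.

The first two of these constructions need a second homology class or a Lagrangian sphere, and Rubin-Blaier's needs odd cohomology. Projective space has none of these. The unitary group is known to remain essential in $\Symp(\CP^m)$ \cite{Re,KMc}, and the question has been whether there is anything else, that is, whether Gromov's theorem extends to $m\ge3$. See \cite[Chapter 14]{MS} and \cite[Section 2]{Sm} for this circle of problems. We show that it does not.

\begin{theorem}\label{thm:CP}
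Give $\CP^m$ the Fubini--Study form.
\begin{enumerate}
\item For $m=6$ and for all sufficiently large $m$, the inclusion
\[
PU(m+1)\longrightarrow\Symp(\CP^m)
\]
is not a homotopy equivalence. It fails to be surjective on $\pi_k$ for infinitely many $k$.
\item For all sufficiently large $m$, there is a $k$ with $\KK_k(\CP^m)\neq0$.
\end{enumerate}
\end{theorem}

The class in (2) gives a Hamiltonian $\CP^m$-bundle over a sphere which is smoothly trivial, but whose structure group does not reduce to $PU(m+1)$. The only feature of projective space needed for (2) is the Euler sequence.

\begin{definition}
We say that $M$ has \textbf{defect at most $a$} if there are complex line bundles $L,L_1,\dots,L_a$ on $M$ with
\begin{equation}\label{eq:defect}
TM\oplus L_1\oplus\dots\oplus L_a\cong L^{\oplus(m+a)}.
\end{equation}
\end{definition}

A linear symplectic torus has defect $0$, and $\CP^m$ has defect at most $1$. A smooth complete intersection of codimension $c$ in projective space has defect at most $c+1$.

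\begin{theorem}\label{thm:general}
There is an integer $m_0$ with the following property. If $m\ge m_0$ and $M^{2m}$ has defect at most $m/3$, then $\KK_k(M)\ne0$ for some $k$. Moreover, $M$ has exotic families parametrized by Moore spaces of arbitrarily large dimension.
\end{theorem}

So the two exceptions in Seidel's theorem, projective space and the quadric, stop being exceptional in high dimensions, once higher homotopy groups are taken into account.

\begin{remark}
Our classes have positive degree. We do not decide whether $\Symp(\CP^m)$ is connected, and we prove nothing for $3\le m\le5$. We do not compute $m_0$, but Example \ref{ex:pairs} lists explicit dimensions. No holomorphic curves are used.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The starting point is Milnor's nontrivial vector bundle over a Moore space which is topologically trivial \cite[Lemma 9.1]{Mi}; see \cite{CSS} for its relation to derivatives of diffeomorphisms. Commutator constructions in diffeomorphism groups go back to the Milnor and Milnor--Munkres--Novikov pairings \cite{ABK}. Crowley and Schick \cite{CS} used compositions to move exotic spheres into high homotopy groups.

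The closest symplectic work is that of Dimitroglou Rizell and Evans \cite{DE}, who use exotic spheres to produce families on cotangent bundles, and that of Casals, Keating and Smith \cite{CKS}, who use a unitary version of the pairing on a non-standard ball. Our Lemma \ref{lem:raise} is the symplectic Gromoll map of \cite{CKS}. The passage from loops of contactomorphisms to symplectomorphisms is standard; see \cite{DU}. Families from high-dimensional topology also underlie the recent counterexample to the nearby Lagrangian conjecture \cite{OAI}.
\end{remark}

\subsection{Organization of the paper}
The rest of this section defines the invariant and proves the theorems, taking Propositions \ref{prop:local} and \ref{prop:survive} as given. Section \ref{sec:smoothing} extracts a family of diffeomorphisms from smoothing theory, and Section \ref{sec:families} turns it into a family of symplectomorphisms. The two propositions are proved in Sections \ref{sec:comp1} and \ref{sec:comp2} respectively. The appendix contains one lemma on stable homotopy and one on primes.

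\subsection{Background: Moore spaces, Samelson products}\label{subsec:background}
Let $p\ge7$ be a prime. We write $P^k=S^{k-1}\cup_pe^k$ for the Moore space and $q:P^k\to S^k$ for the pinch map. The group of stable maps is $\{-,-\}$. The symbol $\doteq$ means equality up to a factor prime to $p$. We use the following classical results.

\begin{itemize}
\item[(H1)] For $k\ge3$ there is a map $A:P^{k+2p-2}\to P^k$ inducing an isomorphism in $K$-theory \cite{Ad,CN}. We choose these compatibly with suspension and write $A^j$ for the iterates.

\item[(H2)] The first $p$-torsion in the homotopy of an odd sphere of dimension at least $3$ is a copy of $\Z/p$ in stem $2p-3$. It is stable, with generator $\alpha_1$, and there is no other $p$-torsion below stem $4p-6$. The double suspension $\pi_i(S^{2l-1})\to\pi_{i+2}(S^{2l+1})$ is a $p$-local isomorphism for $i<2lp-3$. Also $SU(p)$ is $p$-locally equivalent to $S^3\times S^5\times\dots\times S^{2p-1}$. See \cite{Ser}.

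\item[(H3)] The $p$-primary stable stems in degrees $2p(p-1)-2$ and $2p^2-5$ have order $p$. They are generated by $\beta_1$ and $\alpha_1\beta_1$ respectively \cite{To}.

\item[(H4)] For $2\le i\le N$, let $\iota_i$ be a generator of $\pi_{2i-1}SU(N)\cong\Z$. If $N=r+s-1$, the Samelson product $\langle\iota_r,\iota_s\rangle$ is $(r-1)!\,(s-1)!$ times a generator of $\pi_{2N}SU(N)\cong\Z/N!$ \cite{Bo}.
\end{itemize}

Let $\pi:U(p)\cong S^1\times SU(p)\to S^5_{(p)}$ be the projection given by (H2).

\begin{lemma}\label{lem:bott}
If $r+s=p+2$ and $2\le r,s\le p$, then $\pi\circ\langle\iota_r,\iota_s\rangle\doteq\alpha_1$.
\end{lemma}

\begin{proof}
By (H2), $\pi$ identifies the $p$-localization of $\pi_{2p+2}SU(p)$ with that of $\pi_{2p+2}S^5$, which is generated by $\alpha_1$. By (H4) with $N=p+1$, the product is $p$-locally nonzero in $SU(p+1)$. Hence it is $p$-locally nonzero in $SU(p)$.
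\end{proof}

\subsection{The derivative class}
A subscript $c$ denotes compact support, and $W^+$ denotes the one-point compactification of $W$. For an open set $W\subset\R^{2m}$, a based family $\phi:Y\to\Symp_c(W)$ has a derivative
\begin{equation}
D\phi:Y\wedge W^+\longrightarrow\Sp(2m,\R)\simeq U(m).
\end{equation}

\begin{definition}
If $W=\R^{2m}$ and $m\le p$, the \textbf{derivative class}
\begin{equation}
\chi(\phi)\in\{Y\wedge S^{2m},S^5\}_{(p)}
\end{equation}
is the stable class of $D\phi$, followed by $U(m)\subset U(p)$ and by $\pi$.
\end{definition}

Conjugating by a dilation moves $\phi$ into an arbitrarily small ball without changing $\chi(\phi)$. In this way $\phi$ can be placed in a Darboux ball of any $M^{2m}$.

\subsection{Outline of the main argument}

\begin{definition}
A pair $(p,s)$ is \textbf{admissible} if $p\ge23$ is prime, $s$ is even, and
\begin{equation}\label{eq:adm}
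2^{s-1}\equiv1\pmod p,\qquad 3s\ge p+7,\qquad 2s\le p+3.
\end{equation}
\end{definition}

\begin{proposition}[The families]\label{prop:local}
Let $(p,s)$ be admissible and let $2s-4\le m<p$. Put $k_j=2(p+1-m)+2j(p-1)$.
\begin{enumerate}
\item For each $j\ge0$ there is a family $\phi_j:P^{k_j}\to\Symp_c(\R^{2m})$ with $\chi(\phi_j)\doteq\alpha_1qA^j$.
\item There is a family $\psi:S^{2(p^2-m)}\to\Symp_c(\R^{2m})$ with $\chi(\psi)\doteq\alpha_1\beta_1$.
\end{enumerate}
All these families are nullhomotopic in $\Diff_c(\R^{2m})$. The families in \textup{(1)} also exist, with the same properties, when $p=7$, $m=6$ and $j\ge1$.
\end{proposition}

\begin{proof}
See Section \ref{sec:comp1}.
\end{proof}

A contraction in $\Symp(M)$ may leave the ball and move over all of $M$, where the tangent bundle is not trivial. So $\chi$ is not obviously an invariant of the family in $\Symp(M)$. The next result controls the ambiguity.

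\begin{proposition}[The ambiguity]\label{prop:survive}
Suppose that $M^{2m}$ has defect at most $a$, with $m<p$ and $m+a\le p$. Let $Y$ be a simply connected finite complex, and let $\phi:Y\to\Symp_c(B)$ be a family in a Darboux ball $B\subset M$. If $\phi$ is nullhomotopic in $\Symp(M)$, then $\chi(\phi)$ is divisible by $p$.
\end{proposition}

\begin{proof}
See Section \ref{sec:comp2}.
\end{proof}

\begin{theorem}\label{thm:explicit}
Let $(p,s)$ be admissible. Suppose that $M^{2m}$ has defect at most $a$, with $2s-4\le m<p$ and $m+a\le p$. Then $\psi$ and all the $\phi_j$ are exotic families on $M$. In particular
\[
\KK_{2(p^2-m)}(M)\neq0 .
\]
For $M=\CP^6$ and $p=7$, the families $\phi_j$ with $j\ge1$ are exotic.
\end{theorem}

\begin{proof}
The families contract in $\Diff(M)$ by Proposition \ref{prop:local}. The class $\alpha_1qA^j$ is nonzero by Lemma \ref{lem:nonzero}. It lies in a group of exponent $p$, because its source is a Moore space, so it is not divisible by $p$. The class $\alpha_1\beta_1$ is not divisible by $p$, by (H3). Proposition \ref{prop:survive} now shows that none of the families contracts in $\Symp(M)$.
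\end{proof}

\begin{example}\label{ex:pairs}
The pairs $(23,12)$, $(31,16)$, $(73,28)$, $(89,34)$ and $(127,50)$ are admissible. So Theorem \ref{thm:explicit} applies to $\CP^m$ for $m$ in the intervals $[20,22]$, $[28,30]$, $[52,88]$ and $[96,126]$. For instance $\KK_{1018}(\CP^{20})\ne0$, and $\CP^{22}$ has an exotic family parametrized by $S^3\cup_{23}e^4$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For large $m$, Lemma \ref{lem:primes} gives an admissible pair with $2s-4\le m$ and $4m/3<p$. Apply Theorem \ref{thm:explicit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CP}]
Part (2) is a case of Theorem \ref{thm:general}. For (1), let $\mathrm{Fr}$ be the symplectic frame bundle of $\CP^m$. Choose a unitary frame at a point outside the Darboux ball, and consider the orbit map $\Symp(\CP^m)\to\mathrm{Fr}$. Its restriction to $PU(m+1)$ is a homotopy equivalence, since that group acts simply transitively on unitary frames. If $F$ is the homotopy fibre of the orbit map, it follows that
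\[
\pi_k\Symp(\CP^m)\cong\pi_kPU(m+1)\oplus\pi_kF\qquad(k\ge2).
\]
Each $\phi_j$ fixes the chosen frame, so it lifts to $F$. The lift is essential by Theorem \ref{thm:explicit}. Hence $\pi_{k_j}F$ or $\pi_{k_j-1}F$ is nonzero, for every $j\ge1$.
\end{proof}

\section{Background on smoothing theory}\label{sec:smoothing}

\textbf{Notation.} In Sections \ref{sec:smoothing}--\ref{sec:comp1} we are in one of two cases:
\begin{itemize}
\item $(p,s)$ is admissible, $n=2s-4$ and $j\ge0$;
\item $(p,s)=(7,4)$, $n=6$ and $j\ge1$.
\end{itemize}
We put
\[
r=p+2-s,\qquad d=2s-1+2j(p-1),\qquad X=P^{d-n-1}.
\]
In both cases $r$ is odd, $p$ divides $2^{s-1}-1$, and
\begin{equation}\label{eq:ineq}
n/2<r<n<p,\qquad s\le n,\qquad 2s<2p-3,\qquad d-n-1\ge2 .
\end{equation}
In the first case $n\ge16$.

Let $T_k=\Top(k)/O(k)$, and let $C(D^k)$ be the space of smooth concordances of the disc. We need three facts, for $k\ge5$.

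\begin{itemize}
\item[(S1)] There is a weak equivalence $\Diff_c(\R^k)\simeq\Omega^{k+1}T_k$, due to Morlet. Under it, the derivative $\Diff_c(\R^k)\to\Omega^kO(k)$ is induced, up to sign, by $T_k\to BO(k)$. See \cite{BL}, \cite[Essay V]{KS} and \cite{CSS}.

\item[(S2)] The group $\pi_i(T_{k+1},T_k)$ vanishes for $i\le k+1$, and is $\pi_{i-k-2}C(D^k)$ for $i\ge k+2$ \cite{BL,KS}. We have $\pi_0C(D^k)=0$ \cite{Ce}. For $k\ge13$ we have $\pi_1C(D^k)=\Z/2$ and $\pi_2C(D^k)=0$, by Igusa's stability theorem \cite{Ig} and the low homotopy groups of the Whitehead spectrum of a point \cite{Ro}.

\item[(S3)] For even $s\ge4$, the group $\pi_{2s-1}(\Top/O)$ is the finite group of homotopy $(2s-1)$-spheres, and its order is divisible by $2^{s-1}-1$ \cite{KM}. Also $\pi_{2s}(G/\Top)\cong\Z$ \cite{KS}.
\end{itemize}

\begin{proposition}\label{prop:seed}
There is a family $f:\Sigma X\to\Diff_c(\R^n)$ whose derivative
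\[
g:\Sigma X\wedge S^n=P^d\longrightarrow SO(n)
\]
has the following properties.
\begin{enumerate}
\item Its complexification $g_\C:P^d\to SU(n)$ satisfies $g_\C\doteq\iota_s\circ qA^j$.
\item It is nullhomotopic in the space of self-maps of $S^{n-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $2s<2p-3$, the groups $\pi_{2s}BG$ and $\pi_{2s+1}BG$ are finite of order prime to $p$. Hence $\pi_{2s}B\Top$ is $p$-locally $\pi_{2s}(G/\Top)$, which is $\Z_{(p)}$. Consider the exact sequence
\[
\Z=\pi_{2s}BO\longrightarrow\pi_{2s}B\Top\longrightarrow\pi_{2s-1}(\Top/O)\longrightarrow\pi_{2s-1}BO=0 .
\]
By (S3), the third group has order divisible by $p$. So a generator $\gamma$ of $\pi_{2s}BO$ becomes divisible by $p$ in $\pi_{2s}B\Top$. Therefore $\gamma q:P^{2s}\to BO$ is null in $B\Top$, and lifts to $\Top/O$.

By (S2), the groups $\pi_i(\Top/O,T_n)$ with $i\le2s$ are finite $2$-groups. Indeed $2s=n+4$ and $n\ge13$ in the first case, and $2s=n+2$ in the second. The cohomology of $P^{2s}$ with such coefficients vanishes, so there is a further lift $u:P^{2s}\to T_n$.

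Let $f$ correspond under (S1) to $uA^j:P^{d+1}\to T_n$. Then $g=\pm g_0A^j$, where $g_0:P^{2s-1}\to SO(n)$ is adjoint to the image of $u$ in $BO(n)$.

Since $s\le n$, maps $P^{2s-1}\to SU(n)$ are in the stable range. Complexification $\pi_{2s}BO\to\pi_{2s}BU$ is an isomorphism away from $2$. So $(g_0)_\C\doteq\iota_sq$, which proves (1).

By construction, $g$ is null in $\Top(n)$. The action of $O(n)$ on $\R^n\setminus0\simeq S^{n-1}$ factors up to homotopy through $\Top(n)$, which proves (2).
\end{proof}

We represent $f$ by diffeomorphisms $f_{y,\tau}$, with $y\in X$ and $\tau\in\R$. They depend smoothly on $\tau$, are supported in a fixed compact set, and equal the identity for $\tau\notin[0,1]$.

\section{Families of symplectomorphisms}\label{sec:families}

\subsection{Moser's argument}
Let $\omega=d\lambda$ be the standard form on $\R^{2m}$. Let $\TT\subset\GL(2m,\R)$ be the open set of matrices $B$ for which $(1-t)\omega+tB^*\omega$ is nondegenerate for all $t\in[0,1]$. The map $B\mapsto B^*\omega$ makes $\TT$ a principal $\Sp(2m,\R)$-bundle over a star-shaped set. So $\Sp(2m,\R)\subset\TT$ is a homotopy equivalence.

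\begin{lemma}\label{lem:moser}
Let $W\subset\R^{2m}$ be open. A based family $\Phi:Y\to\Diff_c(W)$ whose derivatives lie in $\TT$ is homotopic, through such families, to a family in $\Symp_c(W)$.
\end{lemma}

\begin{proof}
The form $\Phi^*\omega-\omega$ has the compactly supported primitive $\Phi^*\lambda-\lambda$. Moser's argument gives compactly supported isotopies $\mu_t$, continuous in the parameter, with $\mu_t^*\Phi^*\omega=t\omega+(1-t)\Phi^*\omega$. The derivatives of $\Phi\mu_t$ lie in $\TT$, and $\Phi\mu_1$ is symplectic.
\end{proof}

\subsection{Cotangent lifts}
Let
\[
U=\{(x,\xi)\in T^*\R^n:\xi\ne0\}\subset\R^{2n},\qquad\lambda=\langle\xi,dx\rangle .
\]
Write $\xi=e^\rho v$ with $|v|=1$, and put $w=(x,\rho)$. The coordinates $(v,w)$ identify $U$ with $S^{n-1}\times\R^{n+1}$. The sphere $\Lambda=\{w=0\}$ is isotropic. We regard $g$ as a function $g(y,w)$ on $X\wedge S^{n+1}$.

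\begin{proposition}\label{prop:Psi}
For every $\delta>0$ there is a family $\Psi:X\to\Symp_c(U_\delta)$, where $U_\delta=\{|w|<\delta\}$, with the following properties.
\begin{enumerate}
\item After identifying the $\delta$-ball with $\R^{n+1}$, the derivative $D\Psi$ is homotopic to $(y,v,w)\mapsto g_\C(y,w)$.
\item $\Psi$ is nullhomotopic through compactly supported continuous self-maps of $U_\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work on all of $U$. Let $\hat f_{y,\tau}(x,\xi)=(f_{y,\tau}(x),(Df_{y,\tau})^{-T}\xi)$ be the cotangent lift. For small $\varepsilon>0$, set
\[
\Phi_y(x,\xi)=\hat f_{y,\varepsilon\rho}(x,\xi).
\]
This is a self-map of $U$ which is the identity outside a compact set.

Put $\eta=\langle v,dx\rangle$ and $h=\langle v,(Df)^{-1}\partial_\tau f\rangle$, evaluated at $\tau=\varepsilon\rho$. Then $\lambda=e^\rho\eta$ and $\Phi_y^*\lambda=\lambda+\varepsilon e^\rho h\,d\rho$. Hence
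\[
(1-t)\omega+t\Phi_y^*\omega=e^\rho\big(d\rho\wedge(\eta-t\varepsilon\,d'h)+d\eta\big),
\]
where $d'$ differentiates in $(x,v)$ only. The form $d'h$ is bounded independently of $\varepsilon$, and is supported in a fixed compact set of values of $(x,v)$. So for small $\varepsilon$ all these forms are nondegenerate. Then $\Phi_y$ is a proper local diffeomorphism of the simply connected manifold $U$, hence a diffeomorphism. Lemma \ref{lem:moser} deforms $\Phi$ to a symplectic family $\Psi$.

To prove (1), consider the matrices
\[
B_t=D\hat f_{y,\tau}+t\varepsilon\,\partial_\tau\hat f_{y,\tau}\otimes d\rho,\qquad\tau=\varepsilon\rho .
\]
We have $B_1=D\Phi_y$. Since $d\rho\wedge d\rho=0$, we also have $B_t^*\omega=(1-t)\omega+t\Phi_y^*\omega$, so $B_t\in\TT$. The matrix $B_0$ is symplectic and block triangular, with diagonal blocks $Df$ and $(Df)^{-T}$. Scale the off-diagonal block to zero and retract $\GL(n,\R)$ onto $O(n)$. The result is $g_\C$.

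To prove (2), deform the $w$-component of $\Phi_y$ linearly to $w$. After the same retraction, we are left with $(v,w)\mapsto(g(y,w)v,w)$. This family is null by Proposition \ref{prop:seed}(2).

It remains to shrink the support. Viewing $\xi$ as the base coordinate identifies $U$ symplectically with $T^*S^{n-1}\times\R^2$, and $\Lambda$ with the zero section. Scale the cotangent fibres by $t^2$ and the plane by $t$. This multiplies $\omega$ by $t^2$, and for small $t$ it moves any compact set into $U_\delta$. Conjugate $\Psi$ and the nullhomotopy in (2) by such a map. This changes $\Psi$ by a homotopy in $\Symp_c(U)$. Since $U^+\to U_\delta^+$ is a homotopy equivalence, (1) still holds.
\end{proof}

\subsection{Changing the framing}
The sphere $\Lambda$ has dimension $n-1$, so it is subcritical in $\R^{2n}$. A \emph{formal isotropic embedding} of $\Lambda$ is a smooth embedding $i:\Lambda\to\R^{2n}$, together with a path of fibrewise injective linear maps $T\Lambda\to\R^{2n}$ from $Di$ to an isotropic one. We use Gromov's $h$-principle in its parametric form.

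\begin{theorem}[{\cite[Section 3.4.2]{Gr86}, \cite[Theorem 12.4.1]{EM}}]\label{thm:h}
For a closed manifold of dimension less than $n$, the inclusion of its isotropic embeddings in $\R^{2n}$ into its formal isotropic embeddings is a weak homotopy equivalence.
\end{theorem}

Let $Z=S^{2r-n}$, and define
\[
\theta:Z\times\Lambda\longrightarrow Z\wedge\Lambda=S^{2r-1}\xrightarrow{\ 2\iota_r\ }SU(n).
\]

\begin{proposition}\label{prop:frame}
For small $\delta$ there are symplectic embeddings $e_z:U_\delta\to\R^{2n}$, depending continuously on $z\in Z$ and equal to the inclusion at the base point, with the following properties.
\begin{enumerate}
\item The family is homotopic to the constant family through smooth embeddings, relative to the base point.
\item The derivative $Z\times U_\delta\to\Sp(2n,\R)$ is homotopic to $(z,v,w)\mapsto\theta(z,v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
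Since $r<n$, the group $\pi_{2r-1}SO(2n)$ is stable. Since $r$ is odd, it has order at most $2$. So there is a based homotopy $\theta_t$ in $\GL(2n,\R)$ from the identity matrix to $\theta$. The inclusion of $\Lambda$, with the paths $\theta_t(z,\cdot)|_{T\Lambda}$, is a based family of formal isotropic embeddings. Theorem \ref{thm:h} deforms it to a family of isotropic embeddings.

Restriction to $T\Lambda$ is a fibration from $\GL(2n,\R)$ to injective maps, and from $\Sp(2n,\R)$ to isotropic injective maps. So this deformation lifts to a deformation of $\theta_t$. After reparametrizing, we obtain:
\begin{itemize}
\item an isotopy $i_{z,t}$ from the inclusion to isotropic embeddings $i_{z,1}$;
\item maps $b_{z,t}:\Lambda\to\GL(2n,\R)$ extending $Di_{z,t}$, with $b_{z,0}$ the identity, such that $b_{z,1}$ is symplectic and homotopic to $\theta$ in $\Sp(2n,\R)$.
\end{itemize}
All of these are constant at the base point of $Z$.

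For a Euclidean normal vector $\nu$ at $v\in\Lambda$, set
\[
e_{z,t}(v+\nu)=i_{z,t}(v)+b_{z,t}(v)\nu .
\]
By compactness, these maps are embeddings on a common neighbourhood of $\Lambda$. Their derivative along $\Lambda$ is $b_{z,t}$, so $e_{z,1}^*\omega$ agrees with $\omega$ at every point of $\Lambda$. The relative Moser argument isotopes $e_{z,1}$, on a smaller neighbourhood, to a symplectic embedding $e_z$. It does so continuously in $z$, and without changing the derivative along $\Lambda$.
\end{proof}

\section{Computation (I): the derivative}\label{sec:comp1}

We now prove Proposition \ref{prop:local}. We first treat $m=n$, then raise the dimension, and finally replace the Moore space by a sphere.

\subsection{The main term}
Extending by the identity, define
\begin{equation}\label{eq:phi}
\phi_{y,z}=(e_z\Psi_ye_z^{-1})\circ\Psi_y^{-1}\in\Symp_c(\R^{2n}).
\end{equation}
This is the identity if $y$ or $z$ is the base point. So $\phi$ is a family parametrized by
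\[
X\wedge Z=P^{2(p+1-n)+2j(p-1)} .
\]
By Proposition \ref{prop:frame}(1), it is nullhomotopic in $\Diff_c(\R^{2n})$.

\begin{lemma}\label{lem:main}
We have $D\phi\doteq\langle\iota_r,\iota_s\rangle\circ qA^j$. Consequently $\chi(\phi)\doteq\alpha_1qA^j$.
\end{lemma}

\begin{proof}
We compute in the group $[X\wedge Z_+\wedge S^{2n},\Sp(2n,\R)]$, into which $[X\wedge Z\wedge S^{2n},\Sp(2n,\R)]$ injects. A compactly supported self-map of $\R^{2n}$ is linearly homotopic to the identity. So by the chain rule, $D$ takes composition to the product in this group.

At the point $e_z(u)$, for $u\in U_\delta$, the derivative of $e_z\Psi_ye_z^{-1}$ is
\[
De_z(\Psi_yu)\cdot D\Psi_y(u)\cdot De_z(u)^{-1}.
\]
By Proposition \ref{prop:Psi}(2), we may replace $\Psi_yu$ by $u$ in the first factor. The expression is the identity matrix outside a compact subset of $U_\delta$. So by Proposition \ref{prop:frame}(1), we may place it at the point $u$ instead of $e_z(u)$.

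Now apply Propositions \ref{prop:Psi}(1) and \ref{prop:frame}(2). They show that $D\phi$ is represented by the map which is the identity outside $U_\delta$, and on $U_\delta$ is
\[
(y,z,v,w)\longmapsto\theta(z,v)\,g_\C(y,w)\,\theta(z,v)^{-1}\,g_\C(y,w)^{-1}.
\]
This is the Samelson product
\[
\langle2\iota_r,g_\C\rangle:(Z\wedge\Lambda)\wedge(X\wedge S^{n+1})\longrightarrow SU(n),
\]
precomposed with the collapse $S^{2n}\to U_\delta^+\to\Lambda\wedge S^{n+1}$. The collapse has degree $\pm1$. The first claim follows from Proposition \ref{prop:seed}(1) and the naturality of Samelson products. The second follows from Lemma \ref{lem:bott}.
\end{proof}

\subsection{Raising the dimension}

\begin{lemma}\label{lem:raise}
For every family $\phi:\Sigma^2Y\to\Symp_c(\R^{2m})$ there is a family $\phi':Y\to\Symp_c(\R^{2m+2})$ whose derivative is homotopic to $D\phi\oplus1$. If $\phi$ is smoothly nullhomotopic, so is $\phi'$.
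\end{lemma}

\begin{proof}
Write the family as $\phi_{y,\zeta}$, smooth in $\zeta\in\R^2$ and equal to the identity for large $\zeta$. Set
\[
\Phi_y(u,\zeta)=(\phi_{y,\varepsilon\zeta}(u),\zeta).
\]
This is a compactly supported diffeomorphism. Its derivative is block triangular, with diagonal blocks $D\phi$ and $1$, and with an off-diagonal block of size $O(\varepsilon)$. For small $\varepsilon$ it lies in $\TT$, and stays there as the off-diagonal block is scaled to zero. Lemma \ref{lem:moser} gives $\phi'$. Applying the same formula to a smooth nullhomotopy of $\phi$ gives one of $\Phi$.
\end{proof}

Apply Lemma \ref{lem:raise} to the family \eqref{eq:phi}, $m-n$ times. Each application lowers the dimension of the Moore space by two and preserves $\chi$. The final dimension is $k_j$, which is at least $4$ because $m<p$. This proves Proposition \ref{prop:local}(1).

\subsection{From Moore spaces to spheres}
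Take $j=0$ and $Y=P^{k_0}$, so that $\Sigma^{2m}Y=P^{2p+2}$.

Let $H\subset H'$ be the groups of symplectomorphisms and of diffeomorphisms of $\R^{2m}$ supported in the closed unit ball. We may assume that $\phi_0$ takes values in $H$ and contracts in $H'$. Conjugation by a translation or a dilation preserves the property of being symplectic. So the operad of little $2m$-discs acts on $H$ and $H'$, by placing maps in disjoint discs. The inclusion $H\to H'$ and the derivative $H\to\Omega^{2m}\Sp(2m,\R)$ commute with the action.

Hence $\phi_0$ extends to the free algebra on $Y$:
\[
\bar\phi_0:C_{2m}Y\longrightarrow H .
\]
The contraction of $\phi_0$ in $H'$ extends in the same way, so $\bar\phi_0$ is null in $H'$. Since $Y$ is connected, the natural map $C_{2m}Y\to\Omega^{2m}\Sigma^{2m}Y$ is a weak equivalence \cite[Theorem 6.1]{May}. Under it, the derivative of $\bar\phi_0$ is $\Omega^{2m}(D\phi_0)$. Therefore every $\nu\in\pi_{k+2m}(P^{2p+2})$ with $k\ge1$ gives a smoothly trivial class in $\pi_kH$ whose derivative is $D\phi_0\circ\nu$.

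By the double suspension theorem in (H2), the $p$-primary part of $\pi_{2p^2-1}(S^{2p+1})$ is stable. By (H3) it is generated by $\beta_1$, which is killed by the degree $p$ self-map of $S^{2p+1}$. So $\beta_1$ has a coextension $\nu\in\pi_{2p^2}(P^{2p+2})$, with $q\nu=\pm\Sigma\beta_1$. The resulting class $\psi$ has degree $2p^2-2m$, and
\[
\chi(\psi)=\chi(\phi_0)\circ\nu\doteq\alpha_1q\nu\doteq\alpha_1\beta_1 .
\]
This proves Proposition \ref{prop:local}(2). \qed

\section{Computation (II): the ambiguity}\label{sec:comp2}

We now prove Proposition \ref{prop:survive}. Adding copies of $L$ to both sides of \eqref{eq:defect}, we may assume that
\begin{equation}\label{eq:pL}
TM\oplus E\cong L^{\oplus p},
\end{equation}
where $E$ is a sum of line bundles. We take $B$ to be a round ball whose closure lies in a Darboux chart.

\subsection{Clutching}
Let $V$ be a complex vector bundle of rank at least $m$ on $M$, trivialized over $B$. The map $D\phi$ defines a family of automorphisms of $V$, parametrized by $Y$ and supported in $B$. Let $V_\phi$ be the bundle over $\Sigma Y\times M$ obtained by clutching $V$ with this family. Since $B$ is contractible, the isomorphism class of $V_\phi$ does not depend on the trivialization. We write $\mathrm{pr}$ for the projection to $M$.

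\begin{lemma}\label{lem:clutch}
If $\phi$ is nullhomotopic in $\Symp(M)$, then $(L^{\oplus p})_\phi\cong\mathrm{pr}^*L^{\oplus p}$.
\end{lemma}

\begin{proof}
We have two contractions of $\phi$ through self-maps of $M$: the given symplectic one, and the linear homotopy in $B$. Together they define a map
\[
h:\Sigma Y\times M\longrightarrow M
\]
which is the identity over the base point of $\Sigma Y$.

Over the first cone of $\Sigma Y$, the derivative of the symplectic contraction identifies $h^*TM$ with $\mathrm{pr}^*TM$. Over the second cone, the Darboux trivialization of $TB$ does so. Along the equator the two identifications differ by $D\phi$. Hence $h^*TM\cong(TM)_\phi$.

Since $\Sigma Y$ is $2$-connected, restriction $H^2(\Sigma Y\times M;\Z)\to H^2(M;\Z)$ is an isomorphism. So $h^*$ and $\mathrm{pr}^*$ agree on line bundles, and therefore on $E$ and on $L^{\oplus p}$. Using \eqref{eq:pL},
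\[
(L^{\oplus p})_\phi\cong(TM)_\phi\oplus\mathrm{pr}^*E\cong h^*(TM\oplus E)\cong\mathrm{pr}^*L^{\oplus p}.\qedhere
\]
\end{proof}

\subsection{Untwisting the bundle}
Let $Q\to M$ be the unit circle bundle of $L^{\otimes p}$, and trivialize it over $B$. Remove one open cell:
\[
K=Q\setminus\big(B\times(S^1\setminus\{1\})\big).
\]
This is a connected finite complex of dimension at most $2m+1$. For $\CP^m$ it is, up to homotopy, the $2m$-skeleton of a lens space. The projection $K\to M$ is a homeomorphism over $B$. Let $\kappa:K_+\to B^+=S^{2m}$ be the collapse onto that copy of $B$.

\begin{lemma}\label{lem:trivial}
The pullback of $L^{\oplus p}$ to $K$ is trivial.
\end{lemma}

\begin{proof}
Let $\sigma=[L]-1\in K^0(K)$. It is pulled back from $M$, whose dimension is less than $2p$, so $\sigma^p=0$. The bundle $L^{\otimes p}$ is trivial on $K$, so
\[
0=(1+\sigma)^p-1=p\sigma\Big(1+\tfrac{p-1}2\sigma+\dots+\sigma^{p-2}\Big).
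\]
The last factor is a unit. Hence $p\sigma=0$, and $L^{\oplus p}$ is stably trivial on $K$. It has rank $p$ and $\dim K\le2p-1$, so it is trivial.
\end{proof}

\begin{lemma}\label{lem:cycle}
There is a stable map $c:P^{2m}\to K_+$ with $\kappa c=q$.
\end{lemma}

\begin{proof}
The Euler class of $Q$ vanishes mod $p$. By the Gysin sequence, $H_{2m}(Q;\Z/p)\to H_{2m}(M;\Z/p)$ is onto. Since $Q$ is obtained from $K$ by attaching a $(2m+1)$-cell, some class in $H_{2m}(K;\Z/p)$ maps under $\kappa$ to the fundamental class of $S^{2m}$.

Consider the Atiyah--Hirzebruch spectral sequence for the mod $p$ stable homotopy of $K_+$. Its coefficient groups vanish in degrees strictly between $0$ and $2p-3$. So a differential on our class has length at least $2p-2\ge2m$, and can only land in the zeroth column. That column splits off, because $K$ retracts onto a point. Hence the class is represented by a stable map $c$. Finally, $\{P^{2m},S^{2m}\}=\Z/p$ is detected by mod $p$ homology, so $\kappa c=q$.
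\end{proof}

\subsection{Proof of Proposition \ref{prop:survive}}
Suppose that $\phi$ is nullhomotopic in $\Symp(M)$. Pull Lemma \ref{lem:clutch} back to $\Sigma Y\times K$, and use Lemma \ref{lem:trivial}. We find that the trivial bundle of rank $p$ on $K$, clutched by
\begin{equation}\label{eq:null}
Y\wedge K_+\xrightarrow{\ 1\wedge\kappa\ }Y\wedge S^{2m}\xrightarrow{\ D\phi\ }U(p),
\end{equation}
is trivial on $\Sigma Y\times K$. Any trivialization can be corrected by an automorphism pulled back from $K$, so that it is standard over the base point of $\Sigma Y$. Therefore \eqref{eq:null} is nullhomotopic.

Compose with $\pi$ and stabilize. This gives $\chi(\phi)\circ(1\wedge\kappa)=0$. By Lemma \ref{lem:cycle}, $\chi(\phi)\circ(1\wedge q)=0$. The cofibre sequence
\[
Y\wedge P^{2m}\xrightarrow{\ 1\wedge q\ }Y\wedge S^{2m}\xrightarrow{\ p\ }Y\wedge S^{2m}
\]
now shows that $\chi(\phi)$ is divisible by $p$. \qed

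\begin{remark}
The inequality $m<p$ is used in both Lemma \ref{lem:trivial} and Lemma \ref{lem:cycle}. The construction pulls the other way, since it needs $p+1=r+s-1$ with $r<m$ and $2s\le m+4$. This is why the prime has to grow with the dimension.
\end{remark}

\appendix

\section{Two lemmas}

The first lemma is well known, and we include a proof for convenience.

\begin{lemma}\label{lem:nonzero}
The stable map $\alpha_1qA^j$ is nonzero for every $j\ge0$.
\end{lemma}

\begin{proof}
Suspend so that $qA^j$ maps $P^{2i}$ to an even sphere, with $i$ large. By (H1), it pulls the Bott class back to a generator of $\tilde K^0(P^{2i})=\Z/p$.

Suppose that $\alpha_1qA^j=0$. Then $qA^j$ extends over the mapping cone $W$ of $\alpha_1\wedge1:P^{2i+2p-3}\to P^{2i}$. The pullback of the Bott class to $W$ is an eigenvector of the Adams operations which restricts nontrivially to $P^{2i}$.

The pinch map identifies $\tilde K^0(W)$ with $\tilde K^0(W_0)/p$, where $W_0=S^{2i}\cup_{\alpha_1}e^{2i+2p-2}$. The $e$-invariant of $\alpha_1$ has denominator $p$ \cite{Ad}. So $\tilde K^0(W_0)_{(p)}$ has a basis $x,y$, with $y$ vanishing on $S^{2i}$, such that
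\[
\psi^\ell x=\ell^ix+\ell^i\,\frac{\ell^{p-1}-1}{p}\,y,\qquad\psi^\ell y=\ell^{i+p-1}y
\]
for $\ell$ prime to $p$. Let $\ell$ generate $(\Z/p^2)^\times$. Modulo $p$, the operation $\psi^\ell$ is then a nontrivial Jordan block, whose only eigenvectors are the multiples of $y$. These restrict trivially to $P^{2i}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:primes}
For every sufficiently large $m$ there is an admissible pair $(p,s)$ with $2s-4\le m$ and $4m/3<p$.
\end{lemma}

\begin{proof}
The Galois number field $F=\Q(\zeta_7,2^{1/14})$ has odd degree over $\Q(\sqrt{-7},\sqrt2)$, so it does not contain $\sqrt{-1}$. By Chebotarev's theorem, the primes $p\equiv3\pmod4$ that split completely in $F$ have positive natural density. So for large $m$ one of them satisfies $4m/3<p\le7m/5$.

For this prime, $(p-1)/14$ is an odd integer and $2$ is a fourteenth power mod $p$. Put
\[
s=1+\frac{5(p-1)}{14}.
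\]
Then $s$ is even and $2^{s-1}\equiv1\pmod p$. The inequalities in \eqref{eq:adm} hold once $p\ge71$. Finally, $2s-4<5p/7\le m$.
\end{proof}

\end{document}
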